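\documentclass[twoside,10pt]{amsart}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\A{\mathbb{A}}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\O{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\gt{\mathfrak{t}}
\def\Sym{\mathrm{Sym}}
\def\ch{\mathrm{ch}}
\def\spec#1{\mathrm{Spec}(#1)}

\begin{document}

\title[Set-theoretic complete intersections of large codimension]{Set-theoretic complete intersections of large codimension in affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an infinite field of positive characteristic. We show that every local complete intersection of dimension $d$ in $\A^N_k$ is a set-theoretic complete intersection as soon as $N\geq 4d$. The main tool is a splitting principle for projective modules by finite \'etale covers. Over an algebraically closed field of characteristic zero, we reach the same conclusion for surfaces in $\A^N$ with $N\geq 6$.
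\end{abstract}

\maketitle
\tableofcontents


\section{Introduction}

Let $k$ be a field and let $Y\subset \A^N_k$ be a local complete intersection of dimension $d$ and codimension $r=N-d$, for instance a smooth subvariety. Write $I$ for its ideal in $A=k[x_1,\ldots,x_N]$. If $I$ is generated by $r$ elements, then the projective $A/I$-module $I/I^2$ is free. This is one of the oldest reasons to look for freeness criteria such as the one of \cite{Fa}. It also shows that the class of $I/I^2$ in $\widetilde K_0(A/I)$ often prevents $Y$ from being a complete intersection. However, this class depends on $I$ and not only on its radical. A question usually attributed to Murthy (see \cite{Mu1} and the survey \cite{Fo}) asks whether $Y$ is always a \emph{set-theoretic} complete intersection, that is, whether $\sqrt I=\sqrt{(f_1,\ldots,f_r)}$ for some $f_i\in A$. By a theorem of Boraty\'nski \cite{Bo}, it is equivalent to find an ideal with the same radical as $I$ whose conormal module is free of rank $r$.

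For $d=1$ the answer is positive, by work of Ferrand \cite{Fe}, Szpiro \cite{Sz}, Boraty\'nski \cite{Bo} and Mohan Kumar \cite{MK}. In positive characteristic, Cowsik and Nori \cite{CN} even treated arbitrary curves. Suppose next that $k$ is algebraically closed. For $d=2$, Bloch, Murthy and Szpiro \cite{BMS} gave a positive answer when $k=\overline{\F}_p$, and when $Y$ is smooth and not birational to a surface of general type. Lyubeznik \cite{Ly} showed that $N-1$ equations suffice if $d\geq 1$, and that $N-2$ equations suffice if the characteristic is positive and $2\leq d\leq N-4$. To our knowledge these are the best general bounds. In particular, for $d\geq 3$ the question was open however large $N$ is. Our main result is the following (Corollary \ref{affinespace} in the text):

\begin{thm*}
Let $k$ be an infinite field of characteristic $p>0$ and let $Y\subset \A^N_k$ be a local complete intersection of pure dimension $d$. If $N\geq 4d$, then $Y$ is a set-theoretic complete intersection.
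\end{thm*}

Over a finite field the same holds once $N$ exceeds a bound depending only on $d$ and $p$. Thus every smooth affine variety in positive characteristic is the reduced subscheme of a complete intersection. In an arbitrary affine ambient scheme, the conclusion is that $Y$ is the zero set of a section of a vector bundle of rank $r$ (Theorem \ref{main}).

The method is modelled on the proofs of the Adams conjecture. A polynomial map between two vector bundles of the same rank which vanishes only on the zero section allows one to trade a conormal module for another. The power maps of line bundles give Ferrand's construction. The Frobenius map, used for such problems in \cite{CN} and \cite{Ly}, changes the class of the conormal module by an element in the image of $\psi^p-1$. These two operations do not reach every class. In topology, Quillen \cite{Qu1} and Becker--Gottlieb \cite{BG} obtain more maps by pushing the power maps forward along finite coverings. We show that affine schemes in positive characteristic have enough coverings for this purpose (Theorem \ref{induction} in the text):

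\begin{thm*}
Let $R$ be an $\F_p$-algebra and let $E$ be a projective $R$-module of positive rank. There exist a finite \'etale $R$-algebra $S$, an invertible direct summand $L$ of $S\otimes_RE$ and an integer $c\geq 0$ such that $[L^{\otimes j}]=p^c\psi^j[E]$ in $K_0(R)$ for all $j\geq 0$. In particular, $E$ becomes a direct sum of line bundles on a finite \'etale cover.
\end{thm*}

The proof is an algebraic version of the Becker--Gottlieb transfer. It uses the fact, familiar from the work of Kedlaya \cite{Ke} and Achinger \cite{Ac}, that adding $p$-th powers to an \'etale map to affine space can make it finite. The covers so obtained have very large degree. The linear bound $N\geq 4d$ comes from a second construction, based on Dickson invariants, whose size does not depend on that degree.

In characteristic zero there are not enough \'etale covers. For surfaces, we use instead a binary quadratic form which is allowed to degenerate along a curve. This removes the restriction on surfaces of general type in codimension at least $4$ (Theorem \ref{surfaces} in the text):

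\begin{thm*}
Let $k$ be an algebraically closed field of characteristic different from $2$. Every local complete intersection surface in $\A^N_k$ with $N\geq 6$ is a set-theoretic complete intersection.
\end{thm*}

We do not settle Murthy's question in small codimension, nor in characteristic zero when $d\geq 3$.

The sections are arranged in the following way. In Section \ref{admissible} we translate the problem into one about projective modules over the completion of $A$ along $I$, and we collect some general position statements. Section \ref{etale} contains the construction of the finite \'etale covers. Section \ref{dickson} shows how to use a cover of arbitrary degree to modify a conormal module of rank at least $3d$. The main theorem is deduced in Section \ref{proof}. The last section deals with surfaces and depends only on Section \ref{admissible}.

\subsection{Conventions}
Rings are commutative and noetherian. Projective modules are finitely generated and of constant rank, and $\widetilde K_0$ is the group of classes of rank zero. If $S$ is a finite \'etale $R$-algebra and $L$ is an invertible $S$-module, then $L^j$ is its $j$-th tensor power over $S$, and $[L^j]\in K_0(R)$ is the class of the underlying $R$-module. In characteristic $p$, if $q$ is a power of $p$, we write $E^{(q)}$ for the pull-back of $E$ along $a\mapsto a^q$. For a vector $v$, we write $v^{(q)}$ for the vector of the $q$-th powers of its coordinates. A set of negative dimension is empty.


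\section{Admissible modules}\label{admissible}

\subsection{Passing to the completion}
Let $A$ be a ring and let $I$ be an ideal such that $B=A/I$ has finite dimension $d$. Let $R$ be the $I$-adic completion of $A$. The ideal $IR$ lies in the Jacobson radical of $R$, and reduction modulo $I$ is a bijection between isomorphism classes of projective modules over $R$ and over $B$.

\begin{lem}\label{stability}
The following hold over $R$.
\begin{enumerate}[(i)]
\item Any element of $K_0(R)$ of rank $n\geq d$ is the class of a projective module.
\item Two projective modules of rank $>d$ with the same class are isomorphic.
\item A projective module $E$ of rank $n\geq 1$ is a direct summand of any projective module $P$ of rank $\geq n+d$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two assertions are the splitting theorem of Serre and the cancellation theorem of Bass for $B$ (\cite[Chapter IV]{Ba}). For the third, write $[P]-[E]=[P']$ using (i), and apply (ii) to $P$ and $E\oplus P'$.
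\end{proof}

\begin{defin}
A projective $R$-module $P$ is \emph{admissible} if there is a linear map $P\to R$ whose image has the same radical as $IR$.
\end{defin}

If a projective $B$-module maps onto $I/I^2$, then its lift to $R$ maps onto $IR$ and is admissible. Our aim is to go from this module to a free admissible module of the same rank. The reason is the following result of Boraty\'nski \cite{Bo}, whose short proof we recall.

\begin{prop}\label{boratynski}
Suppose that $R^r$ is admissible for some $r\geq 1$. Then a projective $A$-module of rank $r$ maps onto an ideal with the same radical as $I$.
\end{prop}

\begin{proof}
The image of $R^r\to R$ contains a power of $IR$. It is therefore of the form $JR$, where $J\subset A$ satisfies $\sqrt J=\sqrt I$ and $J/J^2=JR/J^2R$. Hence $J=(f_1,\ldots,f_r)+J^2$, and there is $s\in J$ such that $(1-s)J\subset (f_1,\ldots,f_r)$. Put
$$J'=(f_1,\ldots,f_{r-1})+J^{(r-1)!}.$$
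This ideal is generated by $(f_1,\ldots,f_{r-1},f_r^{(r-1)!})$ over $A_{1-s}$, and by $(1,0,\ldots,0)$ over $A_s$. Over $A_{s(1-s)}$ the first row is unimodular, and a unimodular row of this shape is the first row of an invertible matrix by \cite[Theorem 2]{Su2}. We glue the two surjections with this matrix.
\end{proof}

For a projective $R$-module $P$, let $R[[P]]$ be the completion of $\Sym(P)$ along its augmentation ideal, and let $\m\subset R[[P]]$ be the ideal generated by $P$.

\begin{lem}\label{substitution}
Let $P$ be admissible and let $Q$ be projective. Suppose that there is a linear map $Q\to \m$ whose image generates an ideal containing a power of $\m$. Then $Q$ is admissible.
\end{lem}

\begin{proof}
Let $P\to R$ have image $J$ with $\sqrt J=\sqrt{IR}$. As $R$ is $J$-adically complete, this map extends to a homomorphism of $R$-algebras $R[[P]]\to R$. The image of $Q\to R[[P]]\to R$ lies between $J$ and a power of $J$.
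\end{proof}

\begin{cor}\label{moves}
Let $P'$ be a projective $R$-module.
\begin{enumerate}[(i)]
\item Let $S$ be a finite \'etale $R$-algebra and let $L$ be an invertible $S$-module. If $L\oplus P'$ is admissible, so is $L^m\oplus P'$ for any $m\geq 1$.
\item If $R$ is an $\F_p$-algebra and $E\oplus P'$ is admissible, so is $E^{(p)}\oplus P'$.
\end{enumerate}
\end{cor}

\begin{proof}
If $S$ is a product of copies of $R$, then $L=\bigoplus L_i$ and there is an obvious map $\bigoplus L_i^m\to \Sym^m_R(L)$. It does not depend on the numbering of the factors. By descent, it defines a map $L^m\to \Sym^m_R(L)$ for any $S$. For (ii), we use the map $E^{(p)}\to \Sym^p(E)$ given by $1\otimes x\mapsto x^p$. In both cases the augmentation ideal is nilpotent modulo the image, as one checks \'etale locally. We add the identity of $P'$ and apply Lemma \ref{substitution}.
\end{proof}

\subsection{General position}\label{general}
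We will use the following standard remark several times. Let $W$ be a scheme of finite type over an infinite field. Let $\mathcal E$ be a vector bundle on $W$, generated by a finite-dimensional space $\Sigma$ of sections, and let $s_0$ be any section. Let $\Delta\subset \mathcal E$ be a closed subset of codimension $\geq c$ in each fibre. The set of pairs $(w,s)\in W\times\Sigma$ with $(s_0+s)(w)\in\Delta$ has dimension at most $\dim W+\dim \Sigma-c$. Therefore
\begin{equation}\label{count}
\dim\, (s_0+s)^{-1}(\Delta)\leq \dim W-c
\end{equation}
for a general $s\in\Sigma$.

In the next two lemmas, $A$ is a finitely generated algebra over an infinite field $k$. If $M$ is a finitely generated $R$-module, we set
$$Z_j(M)=\{\p\in\spec B\mid \dim_{\kappa(\p)}M\otimes_R\kappa(\p)\geq j\}.$$

\begin{lem}\label{surjection}
Let $n\geq 0$ and suppose that $\dim Z_{n+j}(M)\leq d-j$ for all $j\geq 1$. Then any projective $R$-module $P$ of rank $r\geq n+d$ maps onto $M$.
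\end{lem}

\begin{proof}
Let $\Sigma$ be the $k$-span of a finite set of generators of $\mathrm{Hom}_R(P,M)$. On the reduced scheme $W=Z_\mu(M)-Z_{\mu+1}(M)$, the module $M$ restricts to a vector bundle of rank $\mu$, and $\Sigma$ generates the bundle of homomorphisms from $P$ to it. If $W$ is not empty, the hypothesis gives $\dim W\leq r-\mu$. The non-surjective homomorphisms have codimension at least $r-\mu+1$. By (\ref{count}), a general element of $\Sigma$ is surjective at every point of $\spec B$. It is then surjective by Nakayama's lemma.
\end{proof}

\begin{lem}\label{divisor}
Let $S$ be a finite \'etale $R$-algebra and let $L$ be an invertible $S$-module. There is an ideal $\gt\subset S$ isomorphic to $L$ such that $\dim Z_j(S/\gt^m)\leq d-j$ for all $j,m\geq 1$. In particular, the $R$-module $S/\gt^m$ is generated by $d$ elements.
\end{lem}

\begin{proof}
Let $\Sigma$ be the $k$-span of a finite set of generators of the $R$-module $L^{-1}=\mathrm{Hom}_S(L,S)$. For $t\in\Sigma$, put $\gt=t(L)$. Vanishing at an associated prime of $S$ is a proper linear condition on $t$, so a general $t$ is injective.

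The geometric fibres of $S$ are products of fields. Hence the dimension of a fibre of $S/\gt^m$ is the number of points of the geometric fibre of $\spec S$ at which $t$ vanishes. Let $W_j$ be the scheme of $j$-tuples of distinct points in the fibres of $\spec{S/IS}\to\spec B$. It is finite \'etale over $\spec B$, and it is empty for large $j$. The space $\Sigma$ generates the rank $j$ bundle $\bigoplus_i \mathrm{pr}_i^*L^{-1}$ on $W_j$, and $Z_j(S/\gt^m)$ is the image of the zero locus of $t$. The bound follows from (\ref{count}). The last assertion is Lemma \ref{surjection} with $n=0$.
\end{proof}


\section{Splitting by finite \'etale covers}\label{etale}

In this section, $Y$ is a smooth connected affine scheme over $\F_p$.

\subsection{Deforming a finite scheme into an \'etale one}

\begin{lem}\label{deform}
Let $X$ be an affine scheme, smooth over $Y$, such that $\Omega_{X/Y}$ is free of rank $a$. Let $\phi:X\to \A^a_Y$ be a finite $Y$-morphism. Then there exist a scheme $Z$, finite and flat over $Y\times\A^1$, and a $Y$-morphism $g:Z\to X$ such that:
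\begin{enumerate}[(i)]
\item the fibre $Z_1$ over $1\in\A^1$ is \'etale over $Y$;
\item the cycle $g_*[Z_0]$ is a power of $p$ times the cycle $[\phi^{-1}(0)]$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a closed embedding $i:X\to \A^{a+b}_Y$. Its normal bundle is stably trivial, so it is trivial after increasing $b$. Since $X$ is affine, there are vectors $\nu_1,\ldots,\nu_b\in\O(X)^{a+b}$ forming a basis of a complement of the relative tangent bundle. Consider the $Y$-morphism
$$x:X\times\A^b\to \A^{a+b}_Y,\qquad x(\xi,w)=i(\xi)+\sum_l w_l\nu_l(\xi).$$
Its Jacobian determinant is a polynomial $J\in\O(X)[w_1,\ldots,w_b]$ whose constant term is a unit. The morphism $x$ is \'etale on the affine open set $U$ where $J$ is invertible.

Let $e$ be a power of $p$ greater than the degree of $J$, and put $z_l=w_l^e/J$. We have
$$\O(U)=\O(X)[w,z]/(w_1^e-z_1J,\ldots,w_b^e-z_bJ).$$
Indeed, $J$ is invertible in the right-hand ring: modulo $J$ the $w_l$ are nilpotent, and $J$ is then the sum of a unit and a nilpotent. Since $e>\deg J$, this ring is free over $\O(X)[z]$ on the monomials in $w$ with all exponents less than $e$. Therefore
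$$y=(\phi,z):U\to \A^{a+b}_Y$$
is finite. It is also flat, because source and target are smooth of the same dimension. The scheme $y^{-1}(0)$ is finite and flat of degree $e^b$ over $\phi^{-1}(0)$.

Let $h_1,\ldots,h_n$ generate $\O(U)$ as a module over $\O(Y)[y]$, and write
$$x_ih_\mu=\sum_\nu P_{i\mu\nu}(y)h_\nu.$$
Choose a power $q>1$ of $p$ greater than the degrees of all the polynomials $P_{i\mu\nu}$. Let $s$ be the coordinate on $\A^1$, and define $Z\subset U\times\A^1$ by the equations
$$y_i^q=sx_i,\qquad 1\leq i\leq a+b.$$
In $\O(Z)$, a product $y^\alpha h_\mu$ with some $\alpha_i\geq q$ is an $\O(Y)[s]$-linear combination of products of the same kind with smaller total degree in $y$. Thus $Z$ is finite over $Y\times\A^1$. It is defined by $a+b$ equations in a smooth scheme of relative dimension $a+b$, so it is a relative complete intersection and is flat.

For $s=1$, the differentials of the equations are the $-dx_i$, which form a basis of $\Omega_{U/Y}$. This proves (i). For $s=0$, the flatness of $y$ gives $[Z_0]=q^{a+b}[y^{-1}(0)]$. This proves (ii), with $g$ the projection to $X$.
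\end{proof}

\subsection{The Euler class of a projective bundle}
Let $E$ be a vector bundle of rank $n\geq 2$ on $Y$. Let $\rho:\PP\to Y$ be the bundle of lines in $E$, let $\mathcal L\subset\rho^*E$ be the tautological line bundle, and let $\mathcal T=\mathcal{H}om(\mathcal L,\rho^*E/\mathcal L)$ be the relative tangent bundle. Generators $\theta_1,\ldots,\theta_a$ of the module $\mathrm{End}(E)$ give an exact sequence of vector bundles
$$0\to \mathcal N\to \O_\PP^a\to\mathcal T\to 0.$$
For any power $q$ of $p$, we get generating sections $\theta_i^{(q)}$ of $\mathcal T^{(q)}$.

\begin{lem}\label{section}
Let $q$ be a power of $p$ with $q\geq n^2+\dim Y$. After extending scalars to a finite field whose degree over $\F_p$ is a power of $p$, there is a section $\overline\sigma$ of $\mathcal T^{(q)}$ with the following property. On any geometric fibre of $\rho$, and for any scalars $c_1,\ldots,c_a$, the section $\overline\sigma+\sum c_i\theta_i^{(q)}$ has finitely many zeros.
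\end{lem}

\begin{proof}
Let $H$ be the affine space of $n$-tuples $\sigma=(\sigma_1,\ldots,\sigma_n)$ of forms of degree $q$ in $n$ variables. Let $\Delta_0\subset H$ be the set of tuples with infinitely many common zeros in $\PP^{n-1}$. For such a tuple, some $\sigma_i$ vanishes on a positive-dimensional irreducible component of the zero set of $\sigma_1,\ldots,\sigma_{i-1}$. Vanishing on a given irreducible variety of positive dimension imposes at least $q+1$ linear conditions on a form of degree $q$. Indeed, there are two linear forms whose ratio is not constant on the variety, and the monomials of degree $q$ in these two forms are linearly independent on it. Hence $\Delta_0$ has codimension at least $q+1$.

Let $\Delta$ be the closure of the set of tuples $\sigma(v)+\Theta v^{(q)}$, where $\sigma\in\Delta_0$ and $\Theta$ is an $n\times n$ matrix. Its codimension is at least $q+1-n^2>\dim Y$. It is stable under change of basis, so it defines a closed subset of the vector bundle $\Sym^q(E^\vee)\otimes E^{(q)}$. The union of the extensions of $\F_p$ of $p$-power degree is an infinite field. By (\ref{count}), over one of these extensions the bundle has a section $\sigma$ avoiding $\Delta$. Let $\overline\sigma$ be the induced section of $\mathcal T^{(q)}=\mathcal{H}om(\mathcal L^q,\rho^*E^{(q)}/\mathcal L^q)$.

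On a geometric fibre, the zeros of $\overline\sigma+\sum c_i\theta_i^{(q)}$ are the lines $[v]$ such that $\sigma(v)+\Theta v^{(q)}$ is a multiple of $v^{(q)}$, for a certain matrix $\Theta$. Suppose that they contain an integral curve. The factor of proportionality is a regular function on this complete curve, hence a constant $\mu$. Then $\sigma(v)+(\Theta-\mu)v^{(q)}$ lies in $\Delta_0$, contrary to the choice of $\sigma$.
\end{proof}

\begin{prop}\label{euler}
There exist a finite \'etale morphism $\pi:Y'\to Y$, a $Y$-morphism $f:Y'\to\PP$ and an integer $c\geq 0$ such that $f_*[Y']=p^c\,c_{n-1}(\mathcal T)$ in $CH^{n-1}(\PP)$.
\end{prop}

\begin{proof}
Extending scalars as in Lemma \ref{section} and pushing forward again multiplies a class by a power of $p$. We may therefore suppose that $\overline\sigma$ exists over $Y$. Let $X_0\subset\PP\times\A^a$ be the subscheme
$$\overline\sigma+\sum c_i\theta_i^{(q)}=0,$$
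where the $c_i$ are the coordinates of $\A^a$. It is a torsor under $\mathcal N^{(q)}$ over $\PP$, so it is smooth of relative dimension $a$ over $Y$. The projection $X_0\to\A^a_Y$ is proper with finite fibres. It is thus finite, and $X_0$ is affine. Its fibre over the zero section is the zero scheme of $\overline\sigma$. This scheme has the expected codimension, so its class is $c_{n-1}(\mathcal T^{(q)})=q^{n-1}c_{n-1}(\mathcal T)$.

Let $X$ be the total space of the pull-back of $\mathcal N\oplus\mathcal T^{(q)}$ to $X_0$. Exact sequences of vector bundles split on affine schemes. The tangent bundle of $X$ over $Y$ is therefore the pull-back of
$$\mathcal T\oplus\mathcal N^{(q)}\oplus\mathcal N\oplus\mathcal T^{(q)},$$
and it is trivial of rank $2a$. The relative Frobenius $\mathcal N\to\mathcal N^{(q)}$, together with an isomorphism $\mathcal N^{(q)}\oplus\mathcal T^{(q)}\simeq\O^a$ on $X_0$, gives a finite flat $X_0$-morphism $X\to X_0\times\A^a$ of $p$-power degree. Composing with the projection above, we obtain a finite morphism $\phi:X\to\A^{2a}_Y$. The image of $[\phi^{-1}(0)]$ in $CH^{n-1}(\PP)$ is a power of $p$ times $c_{n-1}(\mathcal T)$.

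Let $Z$ be given by Lemma \ref{deform}. The morphism $Z\to\PP\times\A^1$ is finite, so $[Z_0]$ and $[Z_1]$ have the same image in $CH^{n-1}(\PP)$. We take $Y'=Z_1$.
\end{proof}

\subsection{Consequences for $K_0$}

\begin{thm}\label{induction}
Let $R$ be an $\F_p$-algebra and let $E$ be a projective $R$-module of rank $n\geq 1$. There exist a finite \'etale $R$-algebra $S$, an invertible direct summand $L$ of $S\otimes_RE$ and an integer $c\geq 0$ such that $[L^j]=p^c\psi^j[E]$ in $K_0(R)$ for all $j\geq 0$. In particular, $E$ becomes a direct sum of line bundles on a finite \'etale cover.
\end{thm}

\begin{proof}
We may suppose that $n\geq 2$. The module $E$ is the image of an idempotent matrix of some size $h$. The assertion is stable under base change, so it suffices to treat the universal module on the $\F_p$-scheme $Y$ of idempotent matrices of size $h$ and rank $n$. This scheme is smooth and affine, and it is an affine bundle over a Grassmannian. Hence $K_0(Y)$ is a finitely generated free abelian group, on which the Chern character is injective.

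Take $\pi$ and $f$ as in Proposition \ref{euler}, and put $L=f^*\mathcal L$ and $\xi=c_1(\mathcal L)$. As $\pi$ is \'etale, the Riemann--Roch theorem (\cite[Theorem 15.2]{Fu}) and the projection formula give
$$\ch(\pi_*L^j)=\pi_*\ch(L^j)=p^c\rho_*\big(e^{j\xi}\,c_{n-1}(\mathcal T)\big).$$
To compute the last term, we may suppose by the usual splitting principle that $E=\bigoplus L_i$. Put $x_i=c_1(L_i)$. Then $c_{n-1}(\mathcal T)=\sum_i\prod_{l\neq i}(x_l-\xi)$ is the sum of the classes of the $n$ sections of $\rho$ defined by the $L_i$. So the last term equals $p^c\sum_ie^{jx_i}=p^c\ch(\psi^jE)$, which proves the formula.

The case $j=0$ shows that $S$ has degree $p^cn>0$. The final assertion follows by induction on $n$.
\end{proof}

We will use the theorem in the following form.

\begin{cor}\label{relation}
Let $R$ be an $\F_p$-algebra and let $E$ be a direct summand of rank $n\geq 1$ of $R^h$. There exist a finite \'etale $R$-algebra $S$ whose degree depends only on $p,n,h$, an invertible $S$-module $L$, a power $q\geq 3$ of $p$ and a class $\alpha\in\widetilde K_0(R)$ such that
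$$[E]-n+[L^{q-1}]-[L]=\alpha-\alpha^{(p)}.$$
\end{cor}

\begin{proof}
We work again on the universal scheme $Y$ and put $\Lambda=\widetilde K_0(Y)$. The Chern character decomposes $\Lambda\otimes\Q$ into subspaces on which $\psi^j$ acts as $j^i$, with $i\geq 1$. The determinant of $1-\psi^p$ on $\Lambda$ is a product of integers $1-p^i$. Its absolute value $\delta$ is therefore prime to $p$, and $\delta\Lambda\subset(1-\psi^p)\Lambda$.

Write $\beta=[E]-n=\sum\beta_i$ according to this decomposition. Choose an integer $\delta'$ prime to $p$ such that $\delta'\beta_i\in\Lambda[1/p]$ for all $i$. Then choose a power $q\geq 3$ of $p$ such that $\delta\delta'$ divides $m=q-1$. We get
$$\psi^m\beta=\sum m^i\beta_i\in\delta\Lambda[1/p]\cap\Lambda=\delta\Lambda.$$
Let $(S,L)$ and $c$ be as in Theorem \ref{induction}. Replace $(S,L)$ by the product of $b$ copies of itself, where $b\geq 1$ satisfies $bp^c\equiv 1\pmod\delta$. Then
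$$\beta+[L^m]-[L]=(1-bp^c)\beta+bp^c\psi^m\beta\in\delta\Lambda\subset(1-\psi^p)\Lambda.$$
Finally, $\psi^p\alpha=\alpha^{(p)}$ for every $\alpha$, by the splitting principle.
\end{proof}

\begin{rem}
Theorem \ref{induction} has no analogue in characteristic zero. The complex algebraic sphere of dimension $4$ is simply connected and has trivial Picard group, while its reduced $K_0$ is infinite cyclic.
\end{rem}


\section{Twisted Dickson invariants}\label{dickson}

Corollary \ref{moves}(i) adds $[L^m]-[L]$ to the class of an admissible module, but only if the rank of this module is at least the degree of $S$. In this section we achieve the same in any rank $\geq 3d$.

We keep the notation of Section \ref{admissible}. We suppose that $d\geq 1$ and that $A$ is finitely generated over an infinite field of characteristic $p$. We fix a finite \'etale $R$-algebra $S$ of degree $D$, an invertible $S$-module $L$ and a power $q\geq 3$ of $p$. We choose $\gt\simeq L$ as in Lemma \ref{divisor}, and we put
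$$m=q-1,\qquad n=2d,\qquad C=S/\gt^m.$$
Let $e\in C\otimes_RC$ be the image of the idempotent of $S\otimes_RS$ which is the characteristic function of the diagonal.

\subsection{A Frobenius module}
A \emph{Frobenius module} is a free $R$-module $V$ with an additive map $\varphi:V\to V$ which satisfies $\varphi(ax)=a^q\varphi(x)$ and takes a basis to a basis. For any $R$-algebra $R'$, we extend $\varphi$ to $R'\otimes_RV$ by $\varphi(a\otimes x)=a^q\otimes\varphi(x)$.

\begin{lem}\label{frobenius}
There exist a Frobenius module $V$ of rank $n$, a linear surjection $v:V\to C$ and an element $\lambda\in C\otimes_RV$ such that
$$v(\varphi(x))=v(x)^q\ \text{ for all }x\in V,\qquad \varphi(\lambda)=\lambda,\qquad (1\otimes v)(\lambda)=e.$$
\end{lem}

\begin{proof}
Call a \emph{presentation} a pair consisting of a row $b$ and a column $a$, each with $d$ entries in $C$, such that $e=\sum b_i\otimes a_i$. Presentations exist because $C$ is generated by $d$ elements. In every geometric fibre the tensor $e$ is non-degenerate. Hence, in any presentation, the $a_i$ generate the $R$-module $C$, and so do the $b_i$.

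Let $(b,a)$ and $(b',a')$ be two presentations. We claim that there is a matrix $M\in M_d(R)$ such that $Ma=a'$ and $b'M=b$. First choose $M_0$ with $M_0a=a'$. Then
$$\sum_i(b-b'M_0)_i\otimes a_i=e-e=0.$$
Let $K$ be the module of rows $\tau\in R^d$ such that $\tau a=0$. By right exactness of the tensor product, the row $b-b'M_0$ comes from $C\otimes_RK$. Since the $b'_i$ generate $C$, it is of the form $b'X$, where the rows of the matrix $X$ lie in $K$. The matrix $M=M_0+X$ proves the claim.

By symmetry there is also a matrix $M'$ such that $M'a'=a$ and $bM'=b'$. As in Whitehead's lemma, consider the invertible matrix
\begin{align*}
G&=\begin{pmatrix}1&M\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-M'&1\end{pmatrix}\begin{pmatrix}1&M\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}\\
&=\begin{pmatrix}2M-MM'M&MM'-1\\1-M'M&M'\end{pmatrix}.
\end{align*}
It satisfies $G\binom a0=\binom{a'}0$ and $(b',0)G=(b,0)$.

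As $e^q=e$, we can apply this to $(b',a')=(b^{(q)},a^{(q)})$. Let $V$ be the free module on a column $\epsilon$ of $2d$ symbols. Define $\varphi(\epsilon)=G\epsilon$, $v(\epsilon)=\binom a0$ and $\lambda=(b,0)\epsilon$. The three identities follow.
\end{proof}

We fix such data and describe them \'etale locally.

\begin{defin}
A \emph{chart} consists of an \'etale $R$-algebra $R'$ containing $\F_q$, an isomorphism $R'\otimes S\simeq (R')^D$, a generator $(t_1,\ldots,t_D)$ of $R'\otimes\gt$, a basis $x_1,\ldots,x_n$ of $R'\otimes V$ fixed by $\varphi$, and an integer $j\leq\min(n,D)$, such that:
\begin{enumerate}[(i)]
\item $t_i$ is a unit for $i>j$, so that $R'\otimes C=\prod_{i\leq j}R'/(t_i^m)$;
\item for $i\leq j$, the $i$-th component of $\lambda$ is $x_i$ modulo $t_i^m$, and the $i$-th component of $v$ sends $x_l$ to $\delta_{il}$ for all $l$.
\end{enumerate}
\end{defin}

The $t_i$ are non-zero-divisors, because $\gt$ is invertible.

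\begin{lem}\label{charts}
The charts cover $\spec R$.
\end{lem}

\begin{proof}
Let $O$ be a strict henselization of $R$, and let $V^\varphi$ be the set of fixed vectors of $O\otimes V$. The scheme of fixed vectors is finite \'etale over $R$. Hence, for any proper ideal $\mathfrak b\subset O$, reduction identifies $V^\varphi$ with the set of fixed vectors of $O/\mathfrak b\otimes V$. By Lang's theorem \cite{La} applied over the residue field, $V^\varphi$ is an $\F_q$-vector space of dimension $n$ and $O\otimes_{\F_q}V^\varphi=O\otimes_RV$.

Split $O\otimes S$, and number the factors so that the non-units among the $t_i$ are $t_1,\ldots,t_j$. For $i\leq j$, the $i$-th component of $\lambda$ lifts to a unique $x_i\in V^\varphi$. The $i$-th component of $v$ restricts to a linear form $v_i:V^\varphi\to\F_q$, since $\F_q$ is the set of solutions of $a^q=a$ in the local ring $O/(t_i^m)$. The identity $(1\otimes v)(\lambda)=e$ says that $v_i(x_l)=\delta_{il}$ in the non-zero ring $O/(t_i^m,t_l^m)$, hence in $\F_q$. Complete $x_1,\ldots,x_j$ by a basis of $\bigcap\ker v_i$. These data are defined over some \'etale neighbourhood, where they give a chart.
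\end{proof}

\subsection{The algebra $T$}
Let $V_0$ be the kernel of the surjection $V\to C\to S/\gt$. In a chart it has the basis $t_1x_1,\ldots,t_jx_j,x_{j+1},\ldots,x_n$, so it is projective of rank $n$. To each chart we attach the graded subalgebra
$$T'=R'[t_1x_1,\ldots,t_jx_j,\ x_{j+1},\ldots,x_n,\ x_1^m,\ldots,x_j^m]\subset R'\otimes\Sym(V).$$

\begin{lem}\label{algebra}
There is a graded subalgebra $T\subset\Sym(V)$ such that $R'\otimes T=T'$ in every chart. It is flat and of finite type over $R$, and its fibres are local complete intersections of pure dimension $n$. Its augmentation ideal $T_+$ satisfies
$$T_+/T_+^2\simeq V_0\oplus C.$$
\end{lem}

\begin{proof}
Let $O$ be a strict henselization of a chart $R'$. The algebra $O\otimes T'$ is generated by $V_0$ and by those $x_i^m$ for which $t_i$ is not a unit in $O$. For such an index $i$, the vector $x_i$ is the unique fixed vector lifting the corresponding component of $\lambda$. So $O\otimes T'$ does not depend on the chart. The algebras $T'$ therefore agree on overlaps, and they descend to $R$.

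Sending $y_i$ to $t_ix_i$ and $u_i$ to $x_i^m$ gives an isomorphism
$$R'[y_1,\ldots,y_j,u_1,\ldots,u_j,x_{j+1},\ldots,x_n]/(y_i^m-t_i^mu_i)_{i\leq j}\simeq T'.$$
Indeed, the source is free on the monomials in which each $y_i$ has exponent less than $m$. These are sent to distinct monomials in $x_1,\ldots,x_n$, multiplied by non-zero-divisors. This proves the second assertion.

Since $m\geq 2$, the presentation also shows that $T_+/T_+^2$ is concentrated in the two degrees $1$ and $m$. In degree $1$ it is $V_0$. In degree $m$ it is, in a chart, the direct sum of the modules $R'/(t_i^m)$ generated by the $x_i^m$. We identify this sum with $R'\otimes C$ by sending $x_i^m$ to the $i$-th idempotent. By the first paragraph, these identifications agree on overlaps.
\end{proof}

\begin{lem}\label{invariants}
There are $n$ elements $\delta_0,\ldots,\delta_{n-1}\in T_+$ which generate an ideal of $T$ containing a power of $T_+$.
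\end{lem}

\begin{proof}
In a chart, consider the polynomial
$$\prod_{c\in\F_q^n}\Big(X-\sum c_ix_i\Big)=X^{q^n}+\sum_{l=0}^{n-1}\delta_lX^{q^l}.$$
It has this shape because its roots form an $\F_q$-vector space; the $\delta_l$ are the invariants of Dickson \cite{Di}. Over a strict henselization the product runs over all fixed vectors. It is thus independent of the chart, and $\delta_l\in\Sym(V)$.

Each $\delta_l$ is homogeneous of positive degree, and it is unchanged when one variable is multiplied by an element of $\F_q^\times$. It is therefore a polynomial in the $u_i=x_i^{m}$, $1\leq i\leq n$, and it lies in $T_+$. Substituting $X=x_i$ and dividing by $x_i$, we get the relation
$$u_i^{(q^n-1)/m}+\sum_{l=0}^{n-1}\delta_l\,u_i^{(q^l-1)/m}=0$$
in $T'$. So all the $u_i$ are nilpotent modulo $(\delta_0,\ldots,\delta_{n-1})T'$. The same holds for the other generators of $T'$, whose $m$-th powers are multiples of the $u_i$.
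\end{proof}

\subsection{Modifying an admissible module}

\begin{prop}\label{modification}
Let $P$ be an admissible module of rank $r\geq 3d$. Then there is an admissible module $Q$ of rank $r$ such that $[Q]=[P]+[L^{q-1}]-[L]$.
\end{prop}

\begin{proof}
By Lemmas \ref{divisor} and \ref{algebra}, the module $T_+/T_+^2$ satisfies the hypothesis of Lemma \ref{surjection} with $n=2d$. We thus get an exact sequence
$$0\to K\to P\to T_+/T_+^2\to 0.$$
The module $C$ has the projective resolution $0\to\gt^m\to S\to C\to 0$ over $R$. Hence $K$ is projective of rank $r-n$. Lift the surjection to a linear map $P\to T_+$. It induces a surjection $R[[P]]\to\widehat T$ onto the $T_+$-adic completion of $T$. Let $\mathfrak k\subset\m$ be its kernel. Taking linear parts gives a surjection $\mathfrak k/\m\mathfrak k\to K$.

We claim that this last map is an isomorphism. Let $\p$ be a maximal ideal of $R$, with residue field $\kappa$. As $\widehat T$ is flat over $R$, the module $\mathfrak k/\p\mathfrak k$ is the kernel of
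$$\kappa[[X_1,\ldots,X_r]]\to\widehat T/\p\widehat T.$$
The target is a complete intersection local ring of dimension $n$ by Lemma \ref{algebra}. So this kernel is an ideal generated by $r-n$ elements (\cite[Theorem 21.2]{Ma}). The finitely generated $R$-module $\mathfrak k/\m\mathfrak k$ is therefore locally generated by $r-n$ elements. Since it maps onto a projective module of rank $r-n$, the claim follows.

Lift the inverse isomorphism to a linear map $K\to\mathfrak k$. Its image generates the ideal $\mathfrak k$ by Nakayama's lemma. Lift also $\delta_0,\ldots,\delta_{n-1}$ to $\m$. We obtain a linear map $Q=K\oplus R^n\to\m$. The quotient of $R[[P]]$ by the ideal generated by its image is $\widehat T/(\delta_0,\ldots,\delta_{n-1})$, in which $\m$ is nilpotent by Lemma \ref{invariants}. By Lemma \ref{substitution}, the module $Q$ is admissible. Finally,
$$[Q]-[P]=[V]-[V_0]-[C]=[S/\gt]-[S/\gt^m]=[\gt^m]-[\gt],$$
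and $\gt\simeq L$.
\end{proof}


\section{The main theorem}\label{proof}

\begin{thm}\label{main}
For every prime $p$ and every $d\geq 0$, there is an integer $r_0(d,p)$ with the following property. Let $A$ be an $\F_p$-algebra and let $I\subset A$ be an ideal with $\dim A/I=d$. Suppose that $I/I^2$ is a quotient of a projective $A/I$-module of rank $r\geq 1$, and that one of the following conditions holds:
\begin{enumerate}[(i)]
\item $A$ is finitely generated over an infinite field and $r\geq 3d$;
\item $r\geq r_0(d,p)$.
\end{enumerate}
Then a projective $A$-module of rank $r$ maps onto an ideal with the same radical as $I$.
\end{thm}

\begin{proof}
By hypothesis there is an admissible module $P$ of rank $r$ over the completion $R$. In view of Proposition \ref{boratynski}, it is enough to prove that $R^r$ is admissible. If $d=0$ then $P$ is free, so we suppose that $d\geq 1$.

By Lemma \ref{stability}, we can write $[P]-r=[E]-d$, where $E$ is a direct summand of rank $d$ of $R^{2d}$. Let $S$, $L$, $q$ and $\alpha$ be given by Corollary \ref{relation}. The degree $D$ of $S$ depends only on $d$ and $p$, and we put $r_0(d,p)=D+2d$. There is an admissible module $Q$ of rank $r$ with
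$$[Q]=[P]+[L^{q-1}]-[L]=r+\alpha-\alpha^{(p)}.$$
In case (i), this is Proposition \ref{modification}. In case (ii), the $R$-module $L$ is a direct summand of $P$ by Lemma \ref{stability}, and we use Corollary \ref{moves}(i).

Now write $\alpha=[E']-d$ with $E'$ of rank $d$. As $r\geq 2d$, there is a decomposition $Q\simeq E'\oplus Q'$. By Corollary \ref{moves}(ii), the module $(E')^{(p)}\oplus Q'$ is admissible. Its class is $[Q]+\alpha^{(p)}-\alpha=r$. Since $r>d$, it is free.
\end{proof}

\begin{cor}\label{affinespace}
Let $k$ be a field of characteristic $p>0$ and let $Y\subset\A^N_k$ be a local complete intersection of pure dimension $d$. Suppose that $k$ is infinite and $N\geq 4d$, or that $N\geq d+r_0(d,p)$. Then $Y$ is a set-theoretic complete intersection.
\end{cor}

\begin{proof}
The conormal module of $Y$ is projective of rank $N-d$, and we may suppose that this rank is positive. The projective module given by Theorem \ref{main} is free by the Quillen--Suslin theorem (\cite{Qu2}, \cite{Su1}).
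\end{proof}

In particular, any smooth affine variety over a field of positive characteristic becomes a set-theoretic complete intersection when it is embedded in a large enough affine space.


\section{Surfaces}\label{dimension2}

In this section, $k$ is an algebraically closed field of characteristic different from $2$ and $A$ is a finitely generated $k$-algebra. We keep the notation of Section \ref{admissible} and suppose that $d=2$.

\subsection{A modification of degree two}
The next proposition plays the role of the Frobenius map for modules of rank $2$ with trivial determinant.

\begin{prop}\label{quadratic}
Let $E$ be a projective $R$-module of rank $2$ with trivial determinant, and let $P'$ be a projective module of rank $\geq 1$. Suppose that $P=E\oplus P'$ is admissible. Then there is a projective module $H$ such that $H\oplus R\simeq\Sym^2(E)$ and $H\oplus P'$ is admissible.
\end{prop}

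\begin{proof}
Fix a generator of $\wedge^2E$. A linear map $\chi:\Sym^2(E)\to R$ is a symmetric bilinear form on $E$, and it has a discriminant $t\in R$. Take $\chi$ general in the $k$-span of a finite generating set of such maps. Since $\Sym^2(E)$ has rank $3>d$, the map $\chi$ is surjective by (\ref{count}). Moreover $t$ lies in no associated prime of $R$, as this is a non-empty open condition for each such prime. Put $H=\ker\chi$.

After localizing at a maximal ideal of $R$, the module $E$ has an orthogonal basis $a,b$ such that $u=\chi(a^2)$ is a unit and $a\wedge b$ is the fixed generator. Then $\chi(b^2)=t/u$, and $H$ has the basis
\begin{equation}\label{basis}
\eta=b^2-tu^{-2}a^2,\qquad ab.
\end{equation}
Let $\overline E=E/tE$. The radical $\Lambda$ of $\chi$ on $\overline E$ is an invertible direct summand, locally generated by $b$, and $H/tH=\Lambda\cdot\overline E$. We get a surjection
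$$H/tH\to\Lambda\otimes(\overline E/\Lambda)\simeq \wedge^2\overline E\simeq R/tR$$
whose kernel $\Lambda^2$ is locally generated by $\eta$. Extend it by zero to $G=H\oplus P'$, and lift it to a linear map $\varepsilon_0:G\to R$. The rank of $G$ is at least $3$. Applying (\ref{count}) on the open subset of $\spec B$ where $t$ is invertible, we find a surjection $\varepsilon:G\to R$ congruent to $\varepsilon_0$ modulo $t$. Write $G=G_0\oplus Rg$ with $G_0=\ker\varepsilon$.

We view $G\subset\Sym^2(E)\oplus P'$ as a submodule of $\Sym(P)$, and we consider the algebra $\mathcal A=\Sym(P)/(G_0)$. We claim that $g^2=th$ for some $h\in\mathcal A$. It suffices to check this after localizing at a maximal ideal of $R$ containing $t$. Let $(w_i)$ be a basis of $P'$ there. Then $G_0$ has a basis of the form
$$\eta-t\gamma\, ab,\qquad w_i-t\gamma_i\, ab$$
for some scalars $\gamma,\gamma_i$, and $g$ is a unit multiple of $ab$ modulo $G_0$. In $\mathcal A$ we have
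\begin{equation}\label{division}
(ab)^2=a^2(tu^{-2}a^2+t\gamma\, ab)=t\,(u^{-2}a^4+\gamma a^3b),
\end{equation}
which proves the claim. This localization of $\mathcal A$ is the quotient of a polynomial ring in $a,b$ by a polynomial which is monic in $b$. So $t$ is a non-zero-divisor in it, and $h$ is a unit multiple of $u^{-2}a^4+\gamma a^3b$.

Lift $h$ to $\Sym(P)$. Its constant term is killed by $t$, hence is zero. We now compute the common zeros of $G_0$ and $h$ in the fibre over a prime $\p$ of $R$. If $t\notin\p$, they are the common zeros of $G$, and (\ref{basis}) shows that only the origin occurs. If $t\in\p$, the equations $G_0$ give $w_i=0$ and $b^2=0$, and then $h=0$ gives $a^4=0$ by (\ref{division}). So the augmentation ideal of $\Sym(P)$ is nilpotent modulo $(G_0,h)$. By Lemma \ref{substitution}, the module $G_0\oplus R\simeq H\oplus P'$ is admissible.
\end{proof}

\subsection{Equations of surfaces}
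Let $SK_0(R)$ be the group of classes of rank zero with trivial determinant.

\begin{lem}\label{divisible}
The group $SK_0(R)$ is divisible, and each of its elements has square zero in $K_0(R)$.
\end{lem}

\begin{proof}
We may replace $R$ by $B_{\mathrm{red}}$. Write $\beta\in SK_0$ as $[E]-2$, where $E$ has rank $2$ and trivial determinant. By (\ref{count}), a general linear form on $E$ vanishes on a finite scheme $Z$ contained in the smooth two-dimensional locus. The Koszul complex gives $\beta=-[\O_Z]$. As $E$ is free on $Z$, we get $\beta^2=0$. Conversely, the class of a smooth point of codimension $2$ has trivial determinant. Hence $SK_0$ is the subgroup $F^2K_0$ generated by such points. For a reduced affine surface over an algebraically closed field, this subgroup is divisible (\cite[\S 2]{Mu2}).
\end{proof}

\begin{thm}\label{surfaces}
Let $A$ be a finitely generated algebra over an algebraically closed field $k$ of characteristic different from $2$, and let $I$ be an ideal with $\dim A/I=2$. Suppose that $I/I^2$ is a quotient of a projective $A/I$-module of rank $r\geq 4$. Then a projective $A$-module of rank $r$ maps onto an ideal with the same radical as $I$. In particular, every local complete intersection surface in $\A^N_k$ with $N\geq 6$ is a set-theoretic complete intersection.
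\end{thm}

\begin{proof}
Let $P$ be an admissible module of rank $r$. By Lemma \ref{stability}, the line bundle $L=(\det P)^{-1}$ is a direct summand of $P$. We replace this summand by $L^2$ using Corollary \ref{moves}(i); this is Ferrand's construction. We may thus suppose that $[P]-r$ lies in $SK_0(R)$.

By Lemma \ref{divisible}, there is $\beta\in SK_0(R)$ with $3\beta=r-[P]$. Write $\beta=[E]-2$, where $E$ has rank $2$ and trivial determinant. Since $r\geq 4$, we have $P\simeq E\oplus P'$. The module $H$ of Proposition \ref{quadratic} satisfies
$$[H]=[\Sym^2(E)]-1=[E]^2-2=2+4\beta.$$
The admissible module $H\oplus P'$ therefore has class $[P]+3\beta=r$, and it is free by Lemma \ref{stability}. Proposition \ref{boratynski} gives the first assertion, and the Quillen--Suslin theorem gives the second.
\end{proof}


\end{document}
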